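# The Bacher–Sturm cone conjecture for metric measure spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Euclidean cone over any CD(N−1,N) space of diameter at most π satisfies CD(0,N+1), and that its spherical suspension satisfies CD(N,N+1). For N ≥ 2 we also prove both converses. No smoothness, Hilbertianity or non-branching is assumed.

## 1. Introduction

A metric measure space $(X,d,m)$ is complete and separable, has more than one point, and carries a locally finite measure of full support. For $\mu=\rho m$ put $U_p(\mu)=\int\rho^{1-1/p}dm$.

We use Sturm's condition CD(K,N), with $K\ge0$ [S, BS]. It requires that any absolutely continuous $\mu_0,\mu_1\in\mathcal P_2(X)$ admit an optimal coupling $q$ and a $W_2$-geodesic of absolutely continuous measures such that
$$U_p(\mu_t)\ge\int\Big[\tau^{(1-t)}_{K,p}(d)\,\rho_0^{-1/p}(x_0)+\tau^{(t)}_{K,p}(d)\,\rho_1^{-1/p}(x_1)\Big]dq\tag{1}$$
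for all $t\in(0,1)$ and $p\ge N$. Here $d=d(x_0,x_1)$ and
$$\tau^{(t)}_{K,p}(\theta)=t^{1/p}\Big(\frac{\sin t\theta_p}{\sin\theta_p}\Big)^{1-1/p},\qquad \theta_p=\theta\sqrt{K/(p-1)}.$$
This coefficient is $t$ if $K\theta=0$, and $\infty$ if $\theta_p\ge\pi$.

The cone $\operatorname{Con}(X)$ and the suspension $\Sigma(X)$ have the following metrics and measures:
$$d_{\rm Con}^2=r^2+r'^2-2rr'\cos(d\wedge\pi),\qquad r^Ndr\,dm;$$
$$\cos d_\Sigma=\cos s\cos s'+\sin s\sin s'\cos(d\wedge\pi),\qquad \sin^N\!s\,ds\,dm.$$

**Theorem 1.** *For real $N\ge1$ consider the statements:*

1. *$X$ satisfies CD(N−1,N) and $\operatorname{diam}X\le\pi$.*
2. *$\operatorname{Con}(X)$ satisfies CD(0,N+1).*
3. *$\Sigma(X)$ satisfies CD(N,N+1).*

*Then 1 ⇒ 3 ⇒ 2. If $N\ge2$, the three statements are equivalent.*

The equivalence of 1 and 2 is Conjecture 2.2 of Bacher and Sturm [BS]. Theorem 1 proves its forward direction in all cases, and the whole conjecture for $N\ge2$. We do not prove 2 ⇒ 1 for $1\le N<2$.

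**Previous results.**

- Ohta [O] proved the analogue of 1 ⇒ 2 for the weaker measure contraction property (MCP).
- Bacher and Sturm [BS] proved the equivalences for weighted Riemannian manifolds.
- Ketterer treated Finsler manifolds [K1] and RCD spaces [K2, K4]. The RCD proofs rely on infinitesimal Hilbertianity.
- Calisti, Ketterer and Sämann [CKS] showed that generalized cones over essentially non-branching CD spaces satisfy MCP, and conjectured CD. They proved the converse direction under essential non-branching assumptions on the base and the cone.

The survey [K3] lists the equivalence of 1 and 2 as a conjecture even for essentially non-branching $X$. Our implications 1 ⇒ 2 and 1 ⇒ 3 are new already in that class. Our converse removes the non-branching assumptions.

**Method.** Laschos and Mielke [LM] characterize cones by a two-parameter scaling identity and use it to transfer geometry between a cone and its base. We apply this idea to Ricci bounds. Scaling the two ends of an optimal transport independently preserves optimality, which reduces the dimensional inequality to a dimension-free volume bound. Their quadratic formula for the radius along geodesics then localizes that bound, even when geodesics branch. Theorem 3 converts volume bounds back into density bounds.

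We also borrow several other ideas:

- slicing by level sets of a potential, and time derivatives of Hopf–Lax functions [CM];
- two-dimensional models [CKS];
- finite approximation of targets [CH, Kl];
- separation of geodesics by length [R2].

## 2. Preliminaries

Write $|q|$ for total mass, $q_0,q_1$ for marginals, and $e_t(\gamma)=\gamma_t$. A *plan* is a finite measure on constant-speed geodesics whose endpoint coupling is optimal. We use duality, gluing and compactness of plans as in [V]. By homogeneity, (1) applies to measures of any common mass.

For general $\mu$, compute $U_p(\mu)$ from the absolutely continuous part. For $p>1$ it is weakly upper semicontinuous on measures supported in a fixed compact set. The inequalities of Hölder and Jensen give
$$U_p(\mu)\le m(\operatorname{supp}\mu)^{1/p}|\mu|^{1-1/p},\qquad U_p(F_\#P)\ge\int f^{1/p}dP\quad\text{if }f>0,\ F_\#(fP)\le m.\tag{2}$$

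For a set $G$ of pairs, $Z_t(G)$ is the set of their $t$-intermediate points. A CD(0,n) space is proper and geodesic. By the Brunn–Minkowski inequality [S], it satisfies
$$m(Z_t(E\times\{y\}))\ge(1-t)^n m(E)\quad\text{for all compact }E\text{ and all }y,t.\tag{MC$_n$}$$

We use one standard fact from analysis. Suppose that at each point of a set $\Gamma\subset\mathbb R^k$ a semiconcave function is touched from above and below by $C^2$ functions, with locally uniform bounds. Then its gradient is locally Lipschitz on $\Gamma$, and a.e. on $\Gamma$ the derivative of that gradient is the Alexandrov Hessian.

Let $Y$ be proper and geodesic. A *contact set* is a set
$$G=\{(a,b)\in A\times B:\varphi(a)+\psi(b)=d^2(a,b)/2\},$$
where $A,B\subset Y$ are compact, $\varphi,\psi$ are continuous, and $\varphi(a)+\psi(b)\le d^2(a,b)/2$ on $A\times B$. Every compactly supported optimal coupling lies on a contact set. A measure on $G$ is optimal, and every optimal coupling with the same marginals also lies on $G$.

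**Lemma 2 (exchange).** *Let $0<t<1$, $a\in A$, $b\in B$, and suppose*
$$\frac{d^2(a,z)}{2t}+\frac{d^2(z,b)}{2(1-t)}\le\varphi(a)+\psi(b).$$
*Then equality holds, $(a,b)\in G$, and $z$ is a $t$-intermediate point of $(a,b)$. Consequently, if $(a,b),(a',b')\in G$ share a $t$-intermediate point, then $(a,b')\in G$ shares it too, and the three pairs have the same length.*

*Proof.* The left side is at least $d^2(a,b)/2$, with equality exactly at $t$-intermediate points. For the last assertion, add the expressions for $(a,z,b')$ and $(a',z,b)$. ∎

## 3. From volume bounds to density bounds

Let $A,Z,B$ be compact metric spaces with finite measures $m_A,m_Z,m_B$. Let $T\subset A\times Z\times B$ be compact and have the exchange property
$$(a,z,b),(a',z,b')\in T\ \Longrightarrow\ (a,z,b')\in T.$$
Let $G$ be its projection to $A\times B$. Let $Z(A',B')$ be the projection of $T\cap(A'\times Z\times B')$ to $Z$. Put
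$$M(u,v)=(k_0u^{1/\nu}+k_1v^{1/\nu})^\nu,\qquad \nu\ge1,\ k_0,k_1\ge0.$$
This function is concave and 1-homogeneous.

**Theorem 3.** *Assume that*
$$m_Z(Z(A',B'))\ge M(u,v)|q|\tag{3}$$
*whenever $A',B'$ are compact, $u,v>0$, and $q$ is a measure on $G\cap(A'\times B')$ with $uq_0\le m_A$ and $vq_1\le m_B$.*

*Let $q$ be a finite measure on $G$, and let $f,g>0$ be Borel functions with $fq_0\le m_A$ and $gq_1\le m_B$. Then some measure $P$ on $T$ with end marginals $q_0,q_1$ satisfies*
$$z_\#\big(M(f(a),g(b))P\big)\le m_Z.$$

*Proof.* **Step 1.** We show that if such a $q$ is concentrated on $A'\times B'$, then
$$\int M(f,g)\,dq\le m_Z(Z(A',B')).\tag{4}$$
We may assume $A'=A$, $B'=B$ and $q\ne0$.

Among measures $\eta$ on $G$ with marginals $\alpha m_A,\beta m_B$, where $\alpha,\beta\in L^2$, minimize
$$\tfrac12\|\alpha\|_2^2+\tfrac12\|\beta\|_2^2-|\eta|.$$
This is a quadratic entropy-transport problem in the sense of [LMS]. A minimizer exists by weak compactness. Its first variation gives $\int(\alpha(a)+\beta(b)-1)\,d\eta'\ge0$ for every admissible $\eta'$, with equality for $\eta$. Restrictions of admissible measures are admissible. So $\alpha+\beta\ge1$ holds $\eta'$-a.e. for every $\eta'$, and $\alpha+\beta=1$ holds $\eta$-a.e.

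By Kellerer's theorem [Ke], a Borel set that is null for every coupling of two probability measures is contained in $(N_A\times B)\cup(A\times N_B)$ with $N_A,N_B$ null. Thus, after deleting null subsets of $A$ and $B$,
$$\alpha(a)+\beta(b)\ge1\quad\text{everywhere on }G.\tag{5}$$
Since $\alpha,\beta>0$ holds $\eta$-a.e., the sets $\{\alpha\ge1\}$ and $\{\beta\ge1\}$ are null, and we delete them too. Now $0<\alpha,\beta<1$ on $G$. These deletions do not affect $q$ or $\eta$.

Let $(M_1(s),M_2(s))=\nabla M(1/s,1/(1-s))$ for $0<s<1$. By concavity, $M(u,v)\le M_1(s)u+M_2(s)v$, and $M_2$ is nonincreasing. Take $s=\alpha(a)$ and use (5) and Euler's identity:
$$\int M(f,g)\,dq\le\int_{\alpha>0}M_1(\alpha)\,dm_A+\int_{\beta>0}M_2(1-\beta)\,dm_B=\int M(1/\alpha,1/\beta)\,d\eta.$$

Choose finitely many disjoint intervals $I_l=[s_l,s_l']\subset(0,1)$. Choose compact sets $A_l\subset\{\alpha\in I_l\}$ and $B_l\subset\{1-\beta\in I_l\}$ avoiding the deleted sets. The sets $Z(A_l,B_l)$ are disjoint, because exchange at a common point would contradict (5). Applying (3) to restrictions of $\eta$ gives
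$$m_Z(Z(A,B))\ge\sum_l M\big(1/s_l',1/(1-s_l)\big)\,\eta(A_l\times B_l).$$
The supremum of these sums is $\int M(1/\alpha,1/\beta)\,d\eta$. This proves (4).

**Step 2.** The measures on $T$ with end marginals $q_0,q_1$ form a nonempty compact convex set $\mathcal P$. Fix a continuous $h>0$ on $Z$, and let $P\in\mathcal P$ minimize $\int\log h(z)\,dP$.

Apply Kantorovich duality to the lower semicontinuous cost $\min\{\log h(z):(a,z,b)\in T\}$, which is $+\infty$ off $G$. It gives positive continuous functions $h_0,h_1$ with $h_0(a)h_1(b)\le h(z)$ on $T$ and with $\int\log(h/h_0h_1)\,dP$ arbitrarily small.

Let $\bar h_0(z)$ be the maximum of $h_0(a)$ over triples with middle point $z$, or zero if there are none. Define $\bar h_1$ likewise. Exchange gives $\bar h_0\bar h_1\le h$. By the layer-cake formula and (4),
$$\int h_0h_1M(f,g)\,dP\le\int_0^\infty\!\!\int_0^\infty m_Z(\bar h_0\ge s,\ \bar h_1\ge s')\,ds\,ds'\le\int h\,dm_Z.$$
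Dominated convergence yields $\int hM(f,g)\,dP\le\int h\,dm_Z$.

The map $P\mapsto\int hM(f,g)\,dP$ is continuous on $\mathcal P$, since the end marginals are fixed and $f^{1/\nu},g^{1/\nu}$ can be approximated in $L^\nu$ by continuous functions. The minimax theorem now gives one $P$ that works for every $h$. ∎

By Lemma 2, the triples $(a,z,b)$ with $(a,b)$ in a contact set and $z$ a $t$-intermediate point have the exchange property.

**Corollary 4.** *Let $n\ge2$, and let $Y$ be proper and geodesic with $m(B_R(o))=O(R^n)$ as $R\to\infty$. Then $Y$ satisfies CD(0,n) if and only if*
$$m(Z_{1/2}(G))\ge\Big(\frac{u^{1/n}+v^{1/n}}2\Big)^n|q|\tag{6}$$
*for every measure $q$ on a contact set $G$ and all $u,v>0$ with $uq_0,vq_1\le m$.*

*Proof.* Necessity follows from (1) and (2).

For sufficiency, first let $\mu_i=\rho_im$ have compact support. Theorem 3 with $f=1/\rho_0$ and $g=1/\rho_1$ gives an absolutely continuous midpoint. By (2) and the power mean inequality,
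$$U_p(\mu_{1/2})\ge\tfrac12U_p(\mu_0)+\tfrac12U_p(\mu_1)\quad\text{for all }p\ge n.$$
Dyadic iteration and upper semicontinuity give (1) for all $t$.

In general, restrict an optimal coupling to increasing compact sets and take a weak limit of the resulting plans. For $p>n$ we have $2p-2>n$. Hölder's inequality and the bounded second moments then make the tails of $U_p$ uniformly small, so (1) passes to the limit. Letting $p\downarrow n$ covers $p=n$. Letting $p\to\infty$ shows that every $\mu_t$ is absolutely continuous. ∎

**Lemma 5.** *Let $Y$ be proper and geodesic and satisfy (MC$_n$). Let $\mu_0,\mu_1$ have compact support and equal mass, and let $f>0$ satisfy $f\mu_0\le m$. Then some plan $\Pi$ from $\mu_0$ to $\mu_1$ satisfies*
$$(e_s)_\#(f(\gamma_0)\Pi)\le(1-s)^{-n}m\qquad(0\le s<1).$$

*Proof.* Let $G\subset A\times B$ be any contact set, with projection $E\subset A$. We claim that $m(Z_t(G))\ge(1-t)^nm(E)$.

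Take a finite $\varepsilon$-net $(b_i)$ of $B$. Choose numbers $\psi_i$ within $\varepsilon$ of $\psi(b_i)$ so that any two of the functions
$$z\mapsto \frac{d^2(z,b_i)}{2(1-t)}-\psi_i$$
agree only on a null set. This excludes only countably many values of each $\psi_i-\psi_j$.

Let $E_i$ be the set of $a\in E$ at which $i$ minimizes $d^2(a,b_i)/2-\psi_i$. By the inequality in the proof of Lemma 2, the $i$-th function above is minimal on $Z_t(E_i\times\{b_i\})$. These sets therefore overlap in null sets, and their union has measure at least $(1-t)^nm(E)$. By compactness, the union lies in any given neighbourhood of $Z_t(G)$ when $\varepsilon$ is small. This proves the claim.

Apply Theorem 3 with $M(u,v)=(1-t)^nu$, $m_B=\mu_1$ and $g=1$. This gives the desired bound at a single time $t$.

Now cross a partition of $[0,1]$ step by step, always aiming at $\mu_1$, and glue the steps as a Markov chain. At time $s$ use the weight $(1-s)^n\,\mathbb E[f(\gamma_0)\mid\gamma_s]$. The constants multiply, so the bound holds at all partition times. Refine the partition and take a weak limit. The bound survives because the law of $\gamma_0$ is fixed. ∎

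We will also apply Lemma 5 from both ends towards a fixed midpoint measure. This keeps the marginals at times $0,\frac12,1$, and gives the bounds at times $s$ and $1-s$ with constant $(1-2s)^{-n}$.

## 4. From the base to the cone

**Proposition 6.** *Assume statement 1, and let $k\in\{2,3\}$. Then $C=\operatorname{Con}(X)\times\mathbb R^{k-2}$ satisfies CD(0,n), where $n=N+k-1$.*

Write points as $y=(x,r,h)$, so that $dm_C=r^Ndr\,dh\,dm$. We use two published results:

- CD(N−1,N) implies MCP(N−1,N) [R1].
- The cone over an MCP(N−1,N) space of diameter at most $\pi$ satisfies MCP(0,N+1) [O].

With Fubini's theorem, they show that $C$ satisfies (MC$_n$). Also $X$ satisfies (MC$_N$), so its spheres of positive radius are null. Otherwise, contracting one would produce uncountably many disjoint sets of positive measure.

### Step 1. Two-parameter scaling

Put $\langle y,y'\rangle=rr'\cos d(x,x')+hh'$, so that $d_C^2=|y|^2+|y'|^2-2\langle y,y'\rangle$. For the dilations $\lambda y=(x,\lambda r,\lambda h)$, the scaling identity of [LM] reads
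$$\langle\lambda_0y_0,\lambda_1y_1\rangle=\lambda_0\lambda_1\langle y_0,y_1\rangle.$$
Hence $(y_0,y_1)\mapsto(\lambda_0y_0,\lambda_1y_1)$ maps contact sets to contact sets.

The $t$-intermediate points of $(y_0,y_1)$ are the minimizers of $|y|^2-2\langle(1-t)y_0,y\rangle-2\langle y,ty_1\rangle$. So if $(1-t)\lambda_0=t\lambda_1=\frac12$, the midpoints of $(y_0,y_1)$ are exactly the $t$-intermediate points of $(\lambda_0y_0,\lambda_1y_1)$.

Dilation by $\lambda$ multiplies volume by $\lambda^n$. For $t=v^{1/n}/(u^{1/n}+v^{1/n})$, both $\lambda_0^nu$ and $\lambda_1^nv$ equal the constant in (6). By Corollary 4, it therefore suffices to prove, for each $t\in(0,1)$ and each $q$ on a contact set $G$, that
$$q_0,q_1\le m_C\ \Longrightarrow\ m_C(Z_t(G))\ge|q|.\tag{7}$$
Fix such $t,G,q$. Lemma 5 gives a plan $\Pi$ with end marginals $q_0,q_1$ and
$$(e_s)_\#\Pi,\ (e_{1-s})_\#\Pi\le(1-2s)^{-n}m_C\qquad(s<\tfrac12).\tag{8}$$

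### Step 2. Localization

The *shape* of a pair $(y_0,y_1)$ is $(r_0,h_0,r_1,h_1,\ell)$, where $\ell=d_C(y_0,y_1)$. If $r_0r_1>0$, the shape determines $\theta=d(x_0,x_1)$. Intermediate points satisfy [LM, §2.3]
$$h_t=(1-t)h_0+th_1,\qquad |y_t|^2=(1-t)|y_0|^2+t|y_1|^2-t(1-t)\ell^2.\tag{9}$$
So the shape is determined by $\ell$, by $(r_t,h_t)$, and by either one of $(r_0,h_0)$ and $(r_1,h_1)$. By Lemma 2, pairs in $G$ with a common $t$-intermediate point have the same shape.

Let $G_K$ be the set of pairs in $G$ with shape in $K$. It follows that $K\mapsto m_C(Z_t(G_K))$ is a measure. We show that it dominates $K\mapsto\Pi(\text{shape}\in K)$. There are three degenerate cases.

- Shapes with $r_0r_1=0$ are $\Pi$-null.
- Shapes with $\theta=\pi$ are $\Pi$-null, as in [BS]. For two such pairs with the same $(r_0,h_0)$, cyclical monotonicity gives $-r_1-r_1'\ge r_1'\cos d(x_0,x_1')+r_1\cos d(x_0',x_1)$. Thus $d(x_0',x_1)=\pi$. So for fixed $(r_0,h_0)$ the starting points lie on a sphere, which is null.
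- Geodesics with $\theta=0$ stay in a Euclidean half-space over one point $x$. The density $r^N$ is log-concave, so Euclidean displacement interpolation preserves the upper bound $r^Ndr\,dh$ [V]. Disintegrating in $x$ gives the claim for these shapes.

Now fix a shape with $r_0r_1>0$ and $0<\theta<\pi$, and restrict $\Pi$ to a compact set $K$ of nearby shapes. It remains to prove
$$m_C(Z_t(G_K))\ge(1-o(1))|\Pi|.\tag{10}$$
We choose a small $\delta>0$, then $K$ sufficiently close to the fixed shape, and later a sufficiently small $\varepsilon>0$. Errors $o(1)$ tend to zero uniformly in this order of choices. In multiplicative constants we use the values for the fixed shape.

### Step 3. Flat potentials

Let $\mathcal G$ be the compact set of geodesics with endpoints in $G_K$. Each $\gamma\in\mathcal G$ is a straight segment in the flat sector over a unit-speed geodesic $\eta:[-\theta_0,\theta_1]\to X$ [LM, §§2.2–2.4]. We parametrize $\eta$ so that $\gamma_t$ lies over $\eta(0)$. Put $L=r_0r_1\sin\theta$. If $\gamma_s$ lies over $\eta(\sigma)$, plane geometry gives
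$$\frac{d\sigma}{ds}=\frac L{r_s^2},\qquad\frac{\sin\theta_1}{\sin\theta}=\frac{(1-t)r_0}{r_t},\qquad\frac{\sin\theta_0}{\sin\theta}=\frac{tr_1}{r_t}.\tag{11}$$
Define
$$c(\gamma)=t\ell^2/2-\varphi(\gamma_0)=\psi(\gamma_1)-(1-t)\ell^2/2,\qquad w(\gamma)=(r_t,h_t,c(\gamma)).$$

The model space $W=\operatorname{Con}(\mathbb R)\times\mathbb R^{k-2}$ has points $z=(\alpha,r,h)$. Where $r>0$ it is locally $\mathbb R^k$, with volume $dz=r\,d\alpha\,dr\,dh$. For $x\in X$ put $D_x^\pm(x',r,h)=(\pm d(x,x'),r,h)\in W$, and
$$\Phi_x(z)=\min_{y\in A}\Big[\frac{d_W^2(D_x^-y,z)}{2t}-\varphi(y)\Big],\qquad\Psi_x(z)=\max_{y\in B}\Big[\psi(y)-\frac{d_W^2(z,D_x^+y)}{2(1-t)}\Big].$$
Since $\cos(|\alpha|\wedge\pi)$ is $C^{1,1}$, both $\Phi_x$ and $-\Psi_x$ are locally semiconcave on $\{r>0\}$. The triangle inequalities in $X$ and $W$, together with $\varphi+\psi\le d_C^2/2$, give
$$\Phi_x(\alpha,r,h)\ge\Psi_{x'}(\alpha-d(x,x'),r,h)\qquad(x,x'\in X).\tag{12}$$

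For $x=\eta(\sigma)$ put $z(\gamma,\sigma)=(-\sigma,r_t,h_t)$. This is the $t$-intermediate point of the segment from $D_x^-\gamma_0$ to $D_x^+\gamma_1$. Let $\Gamma_x$ be the set of all such points for a given $x$.

Using $\gamma_0$ and $\gamma_1$ as competitors and applying (12), we get $\Phi_x=\Psi_x=c(\gamma)$ at $z(\gamma,\sigma)$. Both functions are touched there by quadratics, from above with Hessian $I/t$ and from below with Hessian $-I/(1-t)$. Their common gradient $V$ is the velocity of the segment. Thus $V$ is a locally Lipschitz function on $\Gamma_x$, and
$$\partial_\alpha\Phi_x=\partial_\alpha\Psi_x=L\quad\text{on }\Gamma_x.\tag{13}$$

### Step 4. Density bounds near the ends

Choose compact intervals $I_0\subset(-\infty,0)$ and $I_1\subset(0,\infty)$ of parameters $\sigma$. We require that, for every $\gamma\in\mathcal G$, they correspond to times in $(0,\delta)$ and $(1-\delta,1)$ respectively. Let $dw$ be the constant $r_t/L$ times Lebesgue measure $dr\,dh\,dc$.

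We claim that there are measurable functions $j_0,j_1>0$ on $\mathcal G$ with
$$(1-t)j_0+tj_1\le1+o(1),\qquad(\eta(\sigma),w)_\#\big(r_i^{1-N}j_i^{-k}\,\Pi\otimes d\sigma|_{I_i}\big)\le m\otimes dw.\tag{14}$$

By (8) and (11), the image of $\Pi\otimes d\sigma|_{I_0}$ under $(\eta(\sigma),r_s,h_s,s)$ is at most
$$(1+o(1))\,Lr_0^{N-2}\ m\otimes dr\,dh\,ds.$$
For fixed $x$, the triple $(r_s,h_s,s)$ is a locally Lipschitz function of $z\in\Gamma_x$: follow the line $z+(s-t)V(z)$ until it meets $\{\alpha=0\}$. The line crosses this hyperplane with normal speed $L/r_s$. So the Jacobian of this function is
$$(r_s/L)\,\big|\det\big(I+(s-t)\nabla^2\Phi_x\big)\big|\quad\text{a.e. on }\Gamma_x.$$

Disintegrate in $x$ and apply the area formula. The image of $\Pi\otimes d\sigma|_{I_0}$ under $(x,z)$ then has a density with respect to $m\otimes dz$, bounded by
$$r_0^{N-1}\big[\det(I-t\nabla^2\Phi_x(z))+o(1)\big].$$
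For $I_1$, the same argument gives the bound
$$r_1^{N-1}\big[\det(I+(1-t)\nabla^2\Psi_x(z))+o(1)\big].$$

In particular, for a.e. $\gamma$ and a.e. $(\sigma,\sigma')\in I_0\times I_1$, the Hessians
$$H=\nabla^2\Phi_{\eta(\sigma)}(z(\gamma,\sigma)),\qquad H'=\nabla^2\Psi_{\eta(\sigma')}(z(\gamma,\sigma'))$$
exist. Inequality (12) is an equality at these points, so $\operatorname{tr}H\ge\operatorname{tr}H'$. The matrices $I-tH$ and $I+(1-t)H'$ are nonnegative. The arithmetic–geometric mean inequality gives
$$(1-t)\det(I-tH)^{1/k}+t\det(I+(1-t)H')^{1/k}\le1.$$
Let $j_0(\gamma),j_1(\gamma)$ be the essential suprema of these two roots over $\sigma$ and $\sigma'$, each increased by a positive $o(1)$ that absorbs the errors.

Finally, replace the coordinate $\alpha$ by $c$. The function $\Phi_x$ is nondecreasing in $\alpha>0$, and $\Psi_x$ is nondecreasing in $\alpha<0$. By (13), the image of $d\alpha$ on the relevant part of $\Gamma_x$ is at most $(1+o(1))\,dc/L$. This proves (14).

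### Step 5. Geodesics with the same label

Let $w(\gamma)=w(\gamma')$, $\sigma\in I_0$ and $\sigma'\in I_1$. We claim that
$$d(\eta(\sigma),\eta'(\sigma'))\ge\sigma'-\sigma.\tag{15}$$
Moreover, if equality holds, every geodesic between these two points is the arc $\eta''|_{[\sigma,\sigma']}$ of some $\gamma''\in\mathcal G$ with the same $w$.

Suppose the distance is at most $\sigma'-\sigma$. On a geodesic between the two points, choose $x$ at distances at most $-\sigma$ and $\sigma'$ from them. Then $y=(x,r_t,h_t)$ satisfies $d_C(\gamma_0,y)\le t\ell$ and $d_C(y,\gamma_1')\le(1-t)\ell'$.

Since $c(\gamma)=c(\gamma')$, Lemma 2 applies to $(\gamma_0,y,\gamma_1')$ and forces equality throughout. By (9), the pairs $(\gamma_0,\gamma_1)$, $(\gamma_0,\gamma_1')$ and $(\gamma_0',\gamma_1')$ have the same shape. The concatenated curve in $X$ is therefore a geodesic, and it lifts to $\gamma''$.

### Step 6. Applying the curvature bound of $X$

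By (14) we can write $\Pi=\int\Pi_w\,dw$, where for a.e. $w$
$$\eta(\sigma)_\#\big(r_i^{1-N}j_i^{-k}\,\Pi_w\otimes d\sigma|_{I_i}\big)\le m.$$
Let $\sigma_i$ be the centre of $I_i$, and put
$$\zeta=\frac{-\sigma_0}{\sigma_1-\sigma_0},\qquad\lambda_0=\frac{1-t}{1-\zeta},\qquad\lambda_1=\frac t\zeta.$$
Let $\nu_i$ be the image of $\Pi_w\otimes d\xi|_{[0,\varepsilon]}$ under $\eta(\sigma_i+\lambda_i\xi)$.

Any coupling of $\nu_0$ and $\nu_1$ lifts to a coupling of $(\gamma,\xi)$ and $(\gamma',\xi')$. By (15), its cost is at least $\int(\sigma_1+\lambda_1\xi'-\sigma_0-\lambda_0\xi)^2$. This is minimal only when $\xi=\xi'$, and the diagonal coupling attains that minimum. So every optimal coupling has $\xi=\xi'$ and equality in (15). By Step 5, every $\zeta$-intermediate measure is supported in
$$E_w=\{\eta(\xi):\gamma\in\mathcal G,\ w(\gamma)=w,\ 0\le\xi\le\varepsilon\}.$$

The transport distances are $\theta+o(1)$, and $\zeta=\theta_0/\theta+o(1)$. By (11), the coefficients $\tau_{N-1,N}$ satisfy, up to factors $1+o(1)$,
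$$(\tau^{(1-\zeta)})^N\lambda_0r_0^{1-N}=(1-t)^Nr_t^{1-N},\qquad(\tau^{(\zeta)})^N\lambda_1r_1^{1-N}=t^Nr_t^{1-N}.$$
Hence (1) and (2) give
$$m(E_w)^{1/N}(\varepsilon|\Pi_w|)^{1-1/N}\ge(1-o(1))\,\varepsilon\,r_t^{(1-N)/N}\int\big[(1-t)j_0^{-k/N}+tj_1^{-k/N}\big]d\Pi_w.$$
By convexity and (14), the integrand is at least $1-o(1)$. Therefore
$$\int m(E_w)\,dw\ge(1-o(1))\,\varepsilon\,r_t^{1-N}|\Pi|.$$

For an upper bound, fix $(x,r,h)$. If $x\in E_{(r,h,c)}$, then $c=\Phi_x(-\xi,r,h)$ at a point of $\Gamma_x$ with $0\le\xi\le\varepsilon$. By (13), such values of $c$ have measure at most $(1+o(1))L\varepsilon$. They exist only if $(x,r,h)$ lies in an $O(\varepsilon)$-neighbourhood $\mathcal N_\varepsilon$ of $Z_t(G_K)$. Thus
$$\int m(E_w)\,dw\le(1+o(1))\,\varepsilon\,r_t^{1-N}m_C(\mathcal N_\varepsilon).$$
Since $Z_t(G_K)$ is compact, letting $\varepsilon\to0$ gives (10). This proves (7) and Proposition 6. ∎

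## 5. From the cone to the base

**Proposition 7.** *If $N\ge2$, statement 2 implies statement 1.*

Throughout this section, $\tau_p^{(t)}=\tau^{(t)}_{N-1,p}$.

### Step 1. Basic properties of $X$

The cone is proper, so $X$ is compact. Fix $x_1\in X$ and put $F=\{d(\cdot,x_1)\ge\pi\}$. The midpoints between $F\times[1,1+\varepsilon]$ and $(x_1,1)$ lie within $\varepsilon/2$ of the apex. So (MC$_{N+1}$) gives $\varepsilon\,m(F)=O(\varepsilon^{N+1})$, and $m(F)=0$.

Pairs at distance less than $\pi$ are therefore dense. They are joined by projections of cone geodesics. By compactness, $X$ is geodesic and $\operatorname{diam}X\le\pi$.

Next we show that $X$ satisfies (MC$_N$). Disjoint annuli around $x_1$ have disjoint contractions. So it suffices to prove it, up to a factor $1-o(1)$, for a compact $E$ on which $\theta=d(\cdot,x_1)\in(0,\pi)$ is nearly constant.

Put $r(\theta)=\sin((1-t)\theta)/\sin t\theta$. In the plane, the midpoint of $1$ and $r(\theta)e^{i\theta}$ is $r'e^{i(1-t)\theta}$, where
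$$\frac r{2r'}=\frac{\sin((1-t)\theta)}{\sin\theta}\ge1-t.$$
The homothety of ratio $\frac12$ about $1$ maps the strip $r(\theta)\le r\le r(\theta)+\varepsilon$ to a strip of radial width $\varepsilon'$. Comparing areas gives $(1-t)r'\varepsilon'=(1+o(1))r\varepsilon/4$.

Apply (MC$_{N+1}$), with target $(x_1,1)$, to the points over $E$ in the first strip. Their midpoints lie in the second strip, over an $O(\varepsilon)$-neighbourhood of $Z_t(E\times\{x_1\})$. As $\varepsilon\to0$ we obtain
$$m(Z_t(E\times\{x_1\}))\ge(1-o(1))(1-t)(r/2r')^{N-1}m(E),$$
which proves (MC$_N$).

### Step 2. Extendable geodesics

Fix $a>0$. Let $\mathcal G$ consist of all geodesics $\gamma:[-a,1+a]\to X$ with endpoints in a given contact set and speed $\ell\in[\Theta,\Theta']$, where $\Theta>0$. Put $X_t=e_t(\mathcal G)$. By Lemma 2, two such geodesics that meet at the same interior time have equal speed and can be concatenated there.

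Divide the potentials by $1+2a$, and set
$$Q_s(x)=\min_{y\in A}\Big[\frac{d^2(y,x)}{2(s+a)}-\varphi(y)\Big],\qquad c(\gamma)=Q_0(\gamma_0).$$
Then $Q_t(\gamma_t)=c(\gamma)+t\ell^2/2$, and
$$Q_{s'}(x')\le Q_s(x)+\frac{d^2(x,x')}{2(s'-s)}\qquad(s<s').\tag{16}$$
For $x=\gamma_t$ we have, with equality at $s=t$,
$$\psi(\gamma_{1+a})-\frac{d^2(x,\gamma_{1+a})}{2(1+a-s)}\le Q_s(x)\le\frac{d^2(\gamma_{-a},x)}{2(s+a)}-\varphi(\gamma_{-a}).$$
So for $x\in X_t$ and $0\le t\le1+a/2$ we can define
$$\chi_t(x)=\limsup_{e\to0}\frac{2(Q_{t+e}(x)-Q_t(x))+e\ell^2}{e^2\ell^2}\in\Big[-\frac1{1+a-t},\frac1{t+a}\Big],$$
$$\omega_t=1-t\chi_t,\qquad\kappa_t=\frac{1+(1-t)\chi_t}{\omega_t}.$$
These are bounded Borel functions, and $\omega$ is bounded away from zero. Also $\omega_0=1$, and $\kappa_t>0$ for $t\le1$. We have
$$1/\omega_t=1-t+t\kappa_t,\qquad t\mapsto\kappa_t(\gamma_t)\text{ is nonincreasing}.\tag{17}$$

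To prove the monotonicity, let $t<b$ and $v=1+(b-t)\chi_t>0$. Apply (16) to $\gamma_t$ and $\gamma_b$ at times $t+e$ and $b+ve$. The second-order terms give
$$v^2\chi_b\le\chi_t+(v-1)^2/(b-t)=v\chi_t.$$
Now $\kappa_b$ is increasing in $\chi_b<1/b$, and it equals $\kappa_t$ at the value $\chi_t/v<1/b$. This proves (17).

For fixed $x$, the function $s\mapsto sQ_s(x)$ is concave on $s\ge0$. Its derivative equals $c(\gamma)$ whenever $x=\gamma_s$. Hence, on $\{s\in[0,1+a/2]:x\in X_s\}$, the label $c$ is a nonincreasing Lipschitz function of $s$, with
$$dc/ds=-\ell^2\omega_s(x)\quad\text{a.e.}\tag{18}$$

Call $t\in(0,1)$ *good* if it is a Lebesgue point of $s\mapsto\omega_s1_{X_s}\in L^1(m)$. Almost every $t$ is good.

### Step 3. A volume inequality with exponent $N-1$

**Lemma 8.** *Let $0<t<b\le1$ with $t$ good. Then $T=\{(\gamma_0,\gamma_t,\gamma_b):\gamma\in\mathcal G\}$ satisfies (3) for the measures $m,\omega_tm,\omega_bm$ on $X_0,X_t,X_b$, with*
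$$\nu=N-1,\qquad k_0=\frac{\sin((b-t)\Theta)}{\sin b\Theta},\qquad k_1=\frac{\sin t\Theta}{\sin b\Theta}.$$

*Proof.* Take $q,u,v,A',B'$ as in (3). Lift $q$ to $\mathcal G$. Replace its parts on $[0,b]$ and $[b,1+a]$ using Lemma 5, with weights $u$ and $v/\omega_b$. The resulting plan $\Pi$ lies on $\mathcal G$ and has the same marginals at times $0$ and $b$. For small $\delta$, (17) gives
$$(e_s)_\#(u\Pi)\le(1+o(1))\,\omega_sm\quad(0<s<\delta),$$
$$(e_s)_\#(v\Pi)\le(1+o(1))\,\omega_sm\quad(b<s<b+\delta).$$

Choose $\varepsilon\ll\delta$. Let $\Pi^K$ be the restriction of $\Pi$ to a compact set $K$ of speeds of diameter $\ll\varepsilon^2$, and fix $\bar\ell\in K$. Write $\eta(\sigma)=\gamma_{\sigma/\ell}$. Let $I_0,I_1$ be the middle thirds of $[0,\delta\bar\ell]$ and $[b\bar\ell,(b+\delta)\bar\ell]$, with centres $\sigma_0,\sigma_1$.

Change variables from $s$ to $c$ using (18). We get $\Pi^K=\int\Pi_c\,dc/\bar\ell$, where for a.e. $c$
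$$\eta(\sigma)_\#(u\Pi_c\otimes d\sigma|_{I_0}),\quad\eta(\sigma)_\#(v\Pi_c\otimes d\sigma|_{I_1})\ \le(1+o(1))\,m.\tag{19}$$

Fix $c$ and put $\vartheta=\operatorname{dist}(\cdot,\{Q_0\le c\})$. By (16), $\vartheta(\eta(\sigma))=\sigma$ whenever $c(\gamma)=c$ and $\sigma\ge0$.

Suppose that $\gamma,\gamma'$ both have label $c$ and that $d(\eta(\sigma),\eta'(\sigma'))=\sigma'-\sigma$, with $\sigma\in I_0$ and $\sigma'\in I_1$. Join them by any geodesic between these two points. Run the resulting curve at speed $\ell$ before time $0$ and at speed $\ell'$ afterwards. Its action is
$$a\ell^2/2+(1+a)\ell'^2/2=\varphi(\gamma_{-a})+\psi(\gamma'_{1+a}).$$
Hence $\ell=\ell'$, and the curve belongs to $\mathcal G$ with label $c$. If $\gamma_0\in A'$ and $\gamma_b'\in B'$, it belongs to
$$\mathcal G^\delta=\{\gamma\in\mathcal G:\gamma_0\in A',\ \operatorname{dist}(\gamma_b,B')\le2\pi\delta\}.$$
Let $\mathcal G^\delta_K$ be the part of $\mathcal G^\delta$ with speeds in $K$, and put
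$$E_c=\{\eta(\sigma):\gamma\in\mathcal G_K^\delta,\ c(\gamma)=c,\ t\bar\ell\le\sigma\le(t+\varepsilon)\bar\ell\}.$$

We now lift a planar transport to the cone. Define $\beta\in(0,1)$ and $R>0$ by
$$(1-\beta)e^{i\sigma_0}+\beta e^{i\sigma_1}=Re^{it\bar\ell}.$$
Put
$$\Lambda=(1-\beta)u^{1/\nu}+\beta v^{1/\nu},\qquad\lambda_0=u^{1/\nu}/\Lambda,\qquad\lambda_1=v^{1/\nu}/\Lambda.$$
The homotheties $H_j(z)=e^{i\sigma_j}+\lambda_j(z-Re^{it\bar\ell})$ satisfy $(1-\beta)H_0+\beta H_1=\mathrm{id}$.

Let $D$ be the polar rectangle $R\le|z|\le R+\varepsilon$, $t\bar\ell\le\arg z\le(t+\varepsilon)\bar\ell$. Let $\tilde\mu_j$ be the image of $\Pi_c\otimes dz|_D$ under $(\eta(\arg H_jz),|H_jz|)$. By (19), both $\lambda_0^2u\tilde\mu_0$ and $\lambda_1^2v\tilde\mu_1$ are at most $1+o(1)$ times the cone measure.

The map $(x,r)\mapsto re^{i\vartheta(x)}$ is 1-Lipschitz, and it is isometric on the sector over each $\eta|_{\{\sigma\ge0\}}$. So every optimal coupling of $\tilde\mu_0,\tilde\mu_1$ projects, without loss of distance, to the unique optimal planar coupling $(H_0,H_1)$. By the concatenation property above, its $\beta$-intermediate measures lie in $E_c\times[R,R+\varepsilon]$.

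Since $\lambda_0^2u=\lambda_0^{N+1}\Lambda^{N-1}$ and $\lambda_1^2v=\lambda_1^{N+1}\Lambda^{N-1}$, the condition CD(0,N+1) and (2) give
$$R^N\varepsilon\,m(E_c)\ge(1-o(1))\,\Lambda^{N-1}R\bar\ell\varepsilon^2|\Pi_c|.$$
By the law of sines and $\bar\ell\ge\Theta$, we have $(1-\beta)/R\ge k_0-o(1)$ and $\beta/R\ge k_1-o(1)$. Hence
$$m(E_c)\ge(1-o(1))\,\bar\ell\varepsilon M(u,v)|\Pi_c|.$$
Integrate in $c$ and use (18) again:
$$(1-o(1))M(u,v)|\Pi^K|\le\frac1\varepsilon\int_{t-\varepsilon^2}^{t+\varepsilon+\varepsilon^2}\int_{e_s(\mathcal G_K^\delta)}\omega_s\,dm\,ds.$$

Disjoint sets $K$ give disjoint sets $e_s(\mathcal G^\delta_K)$, and the errors are uniform in $K$. We may therefore sum over disjoint sets $K$ that exhaust the mass. Now let $\varepsilon\to0$. Since $t$ is good and $\mathcal G^\delta$ is compact, the right side has upper limit at most $\int_{e_t(\mathcal G^\delta)}\omega_t\,dm$. Letting $\delta\to0$ proves (3). ∎

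### Step 4. One geodesic for all times

Suppose a measure on $\mathcal G$ has absolutely continuous marginals $\mu_0,\mu_1$ at times $0,1$. We construct another one with these marginals such that
$$U_p(\mu_t)\ge\tau_p^{(1-t)}(\Theta)U_p(\mu_0)+\tau_p^{(t)}(\Theta)U_p(\mu_1)\qquad(0<t<1,\ p\ge N).\tag{20}$$

Take finitely many good times and insert them in decreasing order. If $b$ is the previous time, starting with $b=1$, obtain $\mu_t$ between $\mu_0$ and $\mu_b$ from Lemma 8 and Theorem 3. This is where we need $\nu=N-1\ge1$. With $F_t=\omega_t/\rho_t$, the conclusion is
$$F_t(\gamma_t)\ge\mathbb E\big[M(F_0(\gamma_0),F_b(\gamma_b))\mid\gamma_t\big].\tag{21}$$

Fix $p\ge N$, and put $\Theta_p=\Theta\sqrt{(N-1)/(p-1)}$ and $S(t)=\sin t\Theta_p/\sin\Theta_p$. Let $\tilde k_0,\tilde k_1$ be the coefficients of Lemma 8 with $\Theta_p$ in place of $\Theta$. They satisfy
$$\tilde k_0+\tilde k_1S(1-b)=S(1-t),\qquad\tilde k_1S(b)=S(t).$$
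If $y>0$ solves $y''+\Theta^2y=0$, then $\tilde y=y^{(N-1)/(p-1)}$ satisfies $\tilde y''+\Theta_p^2\tilde y\le0$. Consequently
$$M(u,v)^{1/(p-1)}\ge\tilde k_0u^{1/(p-1)}+\tilde k_1v^{1/(p-1)}.$$

We prove by induction that, for all $\alpha,\beta\ge0$,
$$\int\big((\alpha+\beta\kappa_t)F_t\big)^{1/p}d\mu_t\ge\alpha^{1/p}S(1-t)^{1-1/p}U_p(\mu_0)+\beta^{1/p}S(t)^{1-1/p}U_p(\mu_1).\tag{22}$$
This holds at $t=1$, since $\kappa_1F_1=1/\rho_1$.

For the step from $b$ to $t$, split $\alpha=\alpha'+\alpha''$ in the ratio $\tilde k_0:\tilde k_1S(1-b)$. Since $\kappa_t\ge\kappa_b$ along geodesics, Hölder's inequality gives
$$\big((\alpha+\beta\kappa_t)M(F_0,F_b)\big)^{1/p}\ge\tilde k_0^{1-1/p}(\alpha'F_0)^{1/p}+\tilde k_1^{1-1/p}\big((\alpha''+\beta\kappa_b)F_b\big)^{1/p}.$$
Integrate, and use (21), Jensen's inequality and the induction hypothesis. This yields (22).

By (17), the choice $\alpha=1-t$, $\beta=t$ turns (22) into (20) at the inserted times. Exhaust a countable dense set of good times and take a weak limit. Upper semicontinuity gives (20) for all $t$.

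### Step 5. Conclusion

Let $q$ be an optimal coupling of $\rho_0m$ and $\rho_1m$. If two pairs in its support have length $\pi$, cyclical monotonicity forces $d(x_0',x_1)=\pi$. By Step 1, such pairs are $q$-null.

Let $q^K$ be the restriction of $q$ to lengths in $K=[\Theta,\Theta']\subset(0,\pi)$. Lift it to a plan and apply Lemma 5 from both ends, with weights $1/\rho_0$ and $1/\rho_1$. The lengths remain in $K$, because the midpoint measure is unchanged.

Apply Step 4 on the time interval $[s,1-s]$, reparametrized as $[0,1]$, and let $s\to0$. By (2), we obtain a plan with the end marginals of $q^K$, with lengths in $K$, and with
$$U_p(\mu^K_t)\ge\int\big[\tau_p^{(1-t)}(\Theta)\rho_0^{-1/p}+\tau_p^{(t)}(\Theta)\rho_1^{-1/p}\big]dq^K.$$
For $K=\{0\}$, the stationary plan satisfies the same inequality.

Sum these plans over $\{0\}$ and finitely many disjoint intervals $K$, and add any lift of the rest of $q$. The sum is optimal. By Lemma 2, the measures $\mu_t^K$ are mutually singular for $0<t<1$, so their values of $U_p$ add.

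Let the intervals shrink while exhausting the mass, and take a weak limit. Upper semicontinuity and Fatou's lemma give (1) for all $t$ and all $p\ge N$. Letting $p\to\infty$ shows that each $\mu_t$ is absolutely continuous. Proposition 7 is proved. ∎

## 6. Proof of Theorem 1

The map $(x,s,R)\mapsto(x,R\sin s,R\cos s)$ identifies the cone over $\Sigma(X)$, with radial weight $R^{N+1}$, with the metric measure space $\operatorname{Con}(X)\times\mathbb R$.

**1 ⇒ 3.** By Proposition 6 with $k=3$, this space satisfies CD(0,N+2). Since $N+1\ge2$, Proposition 7 shows that $\Sigma(X)$ satisfies CD(N,N+1).

**3 ⇒ 2.** Proposition 6 with $k=2$, applied to $\Sigma(X)$, shows that $\operatorname{Con}(X)\times\mathbb R$ satisfies CD(0,n+1), where $n=N+1$.

Take $G,q,u,v$ on $\operatorname{Con}(X)$ as in (6). Put $\lambda_0=u^{1/n}$, $\lambda_1=v^{1/n}$ and $\lambda=(\lambda_0+\lambda_1)/2$. Form the product of $q$ with the law of $(\lambda_0\xi,\lambda_1\xi)$, where $\xi$ is uniform on $[0,1]$. This measure lies on a contact set whose midpoint set is $Z_{1/2}(G)\times[0,\lambda]$. Its marginal densities are at most $\lambda_0^{-n-1}$ and $\lambda_1^{-n-1}$.

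Inequality (6) in the product gives $\lambda\,m_{\rm Con}(Z_{1/2}(G))\ge\lambda^{n+1}|q|$. This is (6) for the cone, so Corollary 4 gives statement 2.

**2 ⇒ 1 for $N\ge2$** is Proposition 7. ∎

## References

- [BS] K. Bacher, K.-T. Sturm, *Ricci bounds for Euclidean and spherical cones*, arXiv:1103.0197.
- [CKS] M. Calisti, C. Ketterer, C. Sämann, *Generalized cones admitting a curvature-dimension condition*, arXiv:2506.02723.
- [CH] F. Cavalletti, M. Huesmann, *Existence and uniqueness of optimal transport maps*, arXiv:1301.1782.
- [CM] F. Cavalletti, E. Milman, *The globalization theorem for the curvature-dimension condition*, Invent. Math. 226 (2021).
- [Kl] M. Kell, *Transport maps, non-branching sets of geodesics and measure rigidity*, arXiv:1704.05422.
- [Ke] H. G. Kellerer, *Duality theorems for marginal problems*, Z. Wahrsch. Verw. Gebiete 67 (1984).
- [K1] C. Ketterer, *Ricci curvature bounds for warped products*, arXiv:1209.1325.
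- [K2] C. Ketterer, *Cones over metric measure spaces and the maximal diameter theorem*, arXiv:1311.1307.
- [K3] C. Ketterer, *Warped products and synthetic lower curvature bounds: an overview*, arXiv:2503.05521.
- [K4] C. Ketterer, *Warped products over one-dimensional base spaces and the RCD condition*, arXiv:2506.10809.
- [LM] V. Laschos, A. Mielke, *Geometric properties of cones with applications on the Hellinger–Kantorovich space, and a new distance on the space of probability measures*, J. Funct. Anal. 276 (2019).
- [LMS] M. Liero, A. Mielke, G. Savaré, *Optimal entropy-transport problems and a new Hellinger–Kantorovich distance between positive measures*, Invent. Math. 211 (2018).
- [O] S. Ohta, *Products, cones, and suspensions of spaces with the measure contraction property*, J. London Math. Soc. 76 (2007).
- [R1] T. Rajala, *Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm*, J. Funct. Anal. 263 (2012).
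- [R2] T. Rajala, *Improved geodesics for the reduced curvature-dimension condition in branching metric spaces*, arXiv:1202.6514.
- [S] K.-T. Sturm, *On the geometry of metric measure spaces II*, Acta Math. 196 (2006).
- [V] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
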